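\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{theorem}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Cp}{\C_p}
\newcommand{\N}{{\mathbb N}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ybar}{\overline{Y}}
\newcommand{\Ebar}{\overline{E}}
\newcommand{\lra}{\longrightarrow}
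\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Pic}{Pic}

\title[Convergent orbits]{Convergent orbits, integral points, and the dynamical Mordell-Lang problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the dynamical Mordell-Lang conjecture for curves, under an arbitrary endomorphism of a quasiprojective variety of any dimension, for every orbit that converges $p$-adically or over $\C$ to a cycle with invertible Jacobian. For curves, this removes the homothety hypothesis from a theorem of Ghioca and Tucker. The statement is false for analytic curves, and the proof is global: it uses Siegel's theorem to move the problem to a second prime. For subvarieties of higher dimension and $p$-adically attracting cycles with invertible Jacobian, we show that there are only $O(\log^* N)$ exceptional returns up to time $N$.
\end{abstract}

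\maketitle

\section{Introduction}
\label{intro}

Let $\Phi$ be an endomorphism of a quasiprojective variety $X$ over an algebraically closed field of characteristic zero. To a point $\alpha$ and a closed subvariety $V$ of $X$ we attach the \emph{return set}
$$S(\alpha,V):=\{n\in\N \text{ : } \Phi^n(\alpha)\in V\}.$$
This set contains an infinite arithmetic progression as soon as the orbit of $\alpha$ enters a periodic subvariety of $V$. Ghioca and Tucker \cite[Conjecture 1.7]{GT} predicted that all but finitely many returns arise in this way. We count singletons as arithmetic progressions.

\begin{conjecture}
\label{DML}
The set $S(\alpha,V)$ is a finite union of arithmetic progressions.
\end{conjecture}

In \cite[Theorem 1.3]{GT} they prove the conjecture over $\Cp$ when the closure of the orbit contains a nonsingular cycle whose Jacobian is a homothety $\lambda\cdot\Id$ with $0<|\lambda|_p<1$. In linearizing coordinates such an orbit moves along a line, so the question becomes one about a power series in one variable. A companion result \cite[Theorem 1.6]{GT} deals with orbits that come close to certain indifferent cycles.

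The indifferent case is now well understood, thanks to the $p$-adic interpolation with which Bell, Ghioca, and Tucker \cite{BGT} proved Conjecture~\ref{DML} for \'etale maps (see also \cite{Poonen} and the book \cite{book}). For ramified maps, Xie \cite{Xie} settled the case of polynomial endomorphisms of $\bA^2$, proving along the way a local statement at certain superattracting points of surfaces. A recent preprint of Zhang \cite{Zhang} treats coordinatewise maps on products of curves. In $\bA^g$ with $g\ge 3$ the conjecture is open even when $V$ is a curve. Yang and Zheng \cite{YZ1,YZ2} prove that case for polynomial maps which extend to $\bP^g$ and satisfy a condition on multiplicities at infinity.

At an attracting cycle, no local analytic argument can remove the homothety hypothesis. Benedetto, Ghioca, Kurlberg, and Tucker \cite[Proposition 7.1]{gap} found a series $f\in\bZ_p[[z]]$ such that $f(p^n)=n$ for infinitely many $n$. Two such integers $n<n'$ satisfy $p^n\mid n'-n$. Hence the orbit $(p^n,np^n)$ of the linear contraction $(x,y)\mapsto(px,px+py)$ meets the analytic curve $y=xf(x)$ infinitely often, but along no infinite progression. Yang \cite{Yang} gives a similar example over $\C$, with a diagonal contraction.

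Our main result says that this never happens for an algebraic curve. Below, the Jacobian at a fixed point is the induced map on the Zariski tangent space, and $d(\cdot,\beta)$ is the distance to $\beta$ in any affine chart.

\begin{theorem}
\label{main}
Let $\bK$ be $\C$ or $\Cp$, let $\Phi$ be an endomorphism of a quasiprojective variety $X$ over $\bK$, and let $\alpha\in X(\bK)$. Assume that for some $M\ge 1$ the sequence $\Phi^{Mn}(\alpha)$ converges to a point $\beta\in X(\bK)$, and that one of the following holds:
\begin{enumerate}
\item[(i)] the Jacobian of $\Phi^M$ at $\beta$ is invertible;
\item[(ii)] $\beta$ is an isolated point of $\Phi^{-M}(\beta)$, and
$$\limsup_{n\to\infty}\, d(\Phi^{Mn}(\alpha),\beta)^{1/n}>0.$$
\end{enumerate}
Then for every curve $V\subset X$, the set $S(\alpha,V)$ is a finite union of arithmetic progressions.
\end{theorem}

The point $\beta$ may be singular, the Jacobian may have resonances and Jordan blocks, and $\Phi$ is arbitrary away from the cycle. Over $\C$, the theorem applies to attracting basins, parabolic basins, and stable manifolds of saddles. Condition (ii) allows zero eigenvalues, provided that the convergence is not superexponential. In the setting of \cite{GT} we obtain the following.

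\begin{cor}
\label{closure}
Let $X$, $\Phi$, and $\alpha$ be defined over $\Cp$. Suppose that the closure of the orbit of $\alpha$ contains a fixed point $\beta$ of $\Phi^M$, and that every eigenvalue $\lambda$ of the Jacobian of $\Phi^M$ at $\beta$ satisfies $0<|\lambda|_p\le 1$. Then Conjecture~\ref{DML} holds for $\alpha$ and every curve $V$. In particular, it holds for $\alpha$ and every $V$ if $X$ is an irreducible surface.
\end{cor}

Ghioca and Tucker hoped to attack the general conjecture by showing that an orbit comes close to a suitable periodic point at some prime. A simple part of our argument achieves this, with no hypothesis on $\alpha$, for curves through enough preperiodic points. Call a preperiodic point \emph{good} if its orbit contains a fixed point of some $\Phi^M$ at which the Jacobian of $\Phi^M$ is invertible.

\begin{theorem}
\label{preperiodic}
Let $X$ and $\Phi$ be defined over $\C$, and let $V\subset X$ be an irreducible curve with normalization $Y$. Let $\Sigma\subset Y$ be a nonempty finite set of points lying over good preperiodic points, such that $Y\setminus\Sigma$ is isomorphic to neither $\bA^1$ nor $\bG_m$. Then Conjecture~\ref{DML} holds for $V$ and every $\alpha\in X(\C)$.
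\end{theorem}

Thus three good points on $V$ always suffice, and two suffice if $X$ is affine.

For subvarieties of arbitrary dimension we prove the next result, whose last assertion contains \cite[Theorem 1.3]{GT}. The counting argument comes from the gap principle of \cite{gap}, and the case of a diagonal linear map is noted in \cite{Yang}. We write $\log^*N$ for the number of times that one must apply the logarithm to $N$ to reach a number at most $1$.

\begin{theorem}
\label{sparse}
In the setting of Corollary~\ref{closure}, suppose that the eigenvalues $\lambda_1,\dots,\lambda_g$ of the Jacobian satisfy $0<|\lambda_i|_p<1$. Let $V\subset X$ be any closed subvariety. Then $S(\alpha,V)$ is the union of finitely many arithmetic progressions and a set having $O(\log^*N)$ elements up to $N$.

The last set can be taken to be finite if the Jacobian is diagonalizable, the $\lambda_i$ generate a group of rank one, and no $\lambda_i$ is a monomial of degree at least two in $\lambda_1,\dots,\lambda_g$.
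\end{theorem}

One would like to have Conjecture~\ref{DML} for all convergent orbits and all $V$. We do not prove this: superexponential convergence is left open, and so is the finiteness of the exceptional set in Theorem~\ref{sparse} for general Jacobians when $\dim V\ge 2$. Proposition~\ref{cone} shows that the unrestricted statement is equivalent to the full conjecture.

The idea behind Theorem~\ref{main} is that an orbit can be interpolated at a prime $\ell$ as soon as one of its points has an infinite \emph{backward} orbit of integral points over a fixed $\ell$-adic field. If the orbit meets a curve infinitely often, we follow the returns backwards and obtain a chain of curves through $\beta$, as in \cite{Xie} and \cite{YZ1}. The given absolute value is used only to select a branch at $\beta$ on each curve and to show that these branches map isomorphically to one another. Their Taylor coefficients then lie in a single finitely generated ring. If some return is congruent to $\beta$ along the chosen branch at a new prime $\ell$, the branches provide the backward orbit. The use of an integrality theorem to force such a congruence goes back to \cite{case}, for coordinatewise maps. If there is no such prime, Siegel's theorem shows that the chain consists of rational curves with a common parameter. A linear relation in a Picard group, together with the maximum principle, then carries integrality from the residue disk of $\beta$ to a residue disk containing a return.

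Section~\ref{two-sided} contains the arithmetic tools and the proof of Theorem~\ref{preperiodic}. Theorem~\ref{main} and its corollary are proved in Section~\ref{convergent}, and Theorem~\ref{sparse} in Section~\ref{attracting}.

\begin{notation}
The set $\N$ contains $0$. Varieties are reduced but may be reducible, and curves in $X$ are closed in $X$. The letter $E$ always denotes a finite extension of some $\bQ_\ell$, with ring of integers $\fo$, uniformizer $\varpi$, and algebraic closure $\Ebar$. Unless another norm is specified, $\|\cdot\|$ is the maximum of the absolute values of the coordinates. A \emph{two-sided orbit} is a sequence $(x_n)_{n\in\bZ}$ with $\Phi(x_n)=x_{n+1}$ for all $n$.
\end{notation}

\section{Two-sided orbits}
\label{two-sided}

We say that $(\Phi,\alpha)$ \emph{satisfies ML} if Conjecture~\ref{DML} holds for $\alpha$ and every closed $V\subset X$. Since $\Phi^{Mn+r}(\alpha)\in V$ if and only if $\Phi^{Mn}(\alpha)\in\Phi^{-r}(V)$, it is enough to verify ML for one pair $(\Phi^M,\Phi^m(\alpha))$. If $X$, $\Phi$, and $\alpha$ are defined over a subfield $K$, then it is enough to consider $V$ defined over $K$, because we may replace $V$ by the Zariski closure of the orbit points it contains. Hence ML may be verified after embedding $K$ in any other field. It holds trivially when $\alpha$ is preperiodic.

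The following is a variant of the interpolation theorem of \cite{BGT}. The use of finite differences is taken from \cite{Poonen}.

\begin{proposition}
\label{interpolation}
Let $\Phi$ be an endomorphism of a quasiprojective $\fo$-scheme $\cX$, and let $(x_n)_{n\in\bZ}$ be a two-sided orbit in $\cX(\fo)$. Then $(\Phi,x_0)$ satisfies ML on the generic fiber.
\end{proposition}

\begin{proof}
A two-sided orbit in a finite set is periodic, so $(x_n)$ is periodic modulo every power of $\varpi$. After replacing $\Phi$ by an iterate and $(x_n)$ by the corresponding subsequence, we may assume that all $x_n$ reduce to the same closed point. Let $(A,\fm)$ be the completed local ring of $\cX$ at this point, and let $\sigma:=\Phi^*$. Each $x_n$ gives a local homomorphism $A\lra\fo$. Choose $c\ge 1$ with $|\varpi|^c\le|\ell|^2$. The rings $A/\fm^i$ are finite, so after passing to a further iterate we may assume that $\sigma^2=\sigma$ on $A/\fm^{c+1}$.

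Let $I\subset A$ be the ideal of elements vanishing at every $x_n$; it is stable under $\sigma$. For $h\in A$, the limit $h':=\lim_{k\to\infty}\sigma^{k!}h$ exists, again because the rings $A/\fm^i$ are finite. We have $h'\equiv\sigma h\pmod{\fm^{c+1}}$, while periodicity gives
$$h'(x_n)=\lim_{k\to\infty}h(x_{n+k!})=h(x_n).$$
Thus $\Delta:=\sigma-1$ maps $A$ into $\fm^{c+1}+I$. The rule $\Delta(h_1h_2)=\Delta(h_1)\sigma(h_2)+h_1\Delta(h_2)$ now gives $\Delta(\fm^i+I)\subset\fm^{i+c}+I$ for all $i\ge 0$. Therefore $|(\Delta^kh)(x_0)|\le|\ell|^{2k}$. As $|k!|\ge|\ell|^k$, the series
$$\Theta_h(z):=\sum_{k\ge0}\binom{z}{k}(\Delta^kh)(x_0)$$
is rigid analytic on the closed unit disk, and $\Theta_h(n)=h(x_n)$ for $n\in\N$. By Strassmann's theorem, $\Theta_h$ either vanishes identically or has finitely many zeros in $\N$. Applying this to local equations for the closure of $V$ in $\cX$ finishes the proof.
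\end{proof}

From now on, $K$ is a finitely generated field of characteristic zero, and $R$ is an integrally closed, finitely generated subring with fraction field $K$. To \emph{enlarge} $R$ means to invert finitely many of its nonzero elements. We need a form of Lech's embedding lemma.

\begin{lemma}
\label{embedding}
There is an embedding of $K$ in some field $E$ that sends $R$ into $\fo$. Given $z\in K\setminus R$, we may choose it so that $|z|>1$.
\end{lemma}

\begin{proof}
The ring $R$ is not a field, so it is enough to prove the second assertion. Since $z$ is not integral over $R$, the element $1/z$ lies in a maximal ideal of $R':=R[1/z]$. The residue field is finite, say of characteristic $\ell$. Let $B$ be the quotient of the completion of $R'$ at this ideal by a minimal prime. By flatness, $R'$ injects into $B$. By Cohen's structure theorem, $B$ is finite over a subring $B_0=\bZ_\ell[[T_1,\dots,T_s]]$.

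Every nonzero $r\in R'$ divides, in $B$, some nonzero $b_r\in B_0$. As $R'$ is countable, Baire's theorem gives a point of $(\ell\bZ_\ell)^s$ at which no $b_r$ vanishes. Evaluation at this point extends to a local homomorphism from $B$ to the ring of integers of some $E$. It is injective on $R'$ and sends $1/z$ into the maximal ideal.
\end{proof}

We use Siegel's theorem in the form due to Lang \cite[Chapter 8]{Lang}.

\begin{theorem}
\label{Siegel}
Let $\Ybar$ be a smooth, projective, geometrically irreducible curve over $K$, and let $\psi\in K(\Ybar)$ be nonconstant. If $\psi(y)\in R$ for infinitely many $y\in\Ybar(K)$, then $\Ybar$ has genus zero and $\psi$ has at most two distinct poles over $\overline K$.
\end{theorem}

Suppose now that $X\subset\bP^N$, $\Phi$, and $\alpha$ are defined over $K$. After enlarging $R$, there is a locally closed subscheme $\cX\subset\bP^N_R$ with generic fiber $X$ such that $\Phi$ extends to $\cX$ and $\alpha\in\cX(R)$. We fix such a model. The whole orbit of $\alpha$ lies in $\cX(R)$.

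\begin{lemma}
\label{curve}
Let $C\subset X$ be a geometrically irreducible curve over $K$, let $\pi:Y\lra C$ be its normalization, and let $\Ybar$ be the smooth completion of $Y$. Let $a\in Y(K)$, let $t\in K(Y)$ be a local parameter at $a$, and let $\gamma\in X(K[[t]])$ be the expansion of $\pi$ at $a$. Let $\psi\in K(Y)$ be a nonconstant function whose only pole on $\Ybar$ is $a$. Once $R$ is large enough, we have $\gamma\in\cX(R[[t]])$ and the following hold.
\begin{enumerate}
\item[(a)] If $y\in Y(K)\setminus\{a\}$ and $\psi(y)\notin R$, then for some embedding $R\subset\fo$ and some $\tau\in\varpi\fo$ we have $\pi(y)=\gamma(\tau)$.
\item[(b)] There is $\xi\in K(Y)$, with set of poles $\Ybar\setminus Y$, such that $\xi(y)\in R$ for all $y\in Y(K)$ with $\pi(y)\in\cX(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $R$, the curve $\Ybar$ has a smooth projective model in which $a$ is a section, $\psi$ is regular away from this section, and on a neighborhood of the section $t$ generates its ideal and $\pi$ is a morphism to $\cX$. Then $\gamma\in\cX(R[[t]])$. In (a), Lemma~\ref{embedding} gives an embedding with $|\psi(y)|>1$. So $y$ and $a$ have the same reduction, and we take $\tau=t(y)$.

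In (b), take $\xi=0$ if $C$ is complete. Otherwise $C$ is affine and admits a finite morphism to $\bA^1$. A nonzero constant multiple of this function is regular on the closure of $C$ in $\cX$, and we let $\xi$ be its pullback to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{preperiodic}.]
We may assume that $\alpha$ is not preperiodic and that $S(\alpha,V)$ is infinite. Choose $K$ so that all the data, including the points of $\Sigma$, are defined over $K$. For each $a\in\Sigma$ choose $\psi_a$ as in Lemma~\ref{curve}, and choose in the orbit of $\pi(a)$ a fixed point $\beta_a$ of $\Phi^M$ with invertible Jacobian, using the same $M$ for all $a$. Enlarge $R$ so that the lemma applies at every $a$, and so that $\Phi^M$ is unramified along each section $\beta_a\in\cX(R)$.

Infinitely many $y\in Y(K)$ lie over the orbit of $\alpha$. The function $\xi+\sum_a\psi_a$ has a pole at every point of $\Ybar$ outside $Y\setminus\Sigma$. By Theorem~\ref{Siegel} and our hypothesis, it takes values in $R$ at only finitely many of these $y$. Hence $\psi_a(y)\notin R$ for some such $y$ and some $a$. By Lemma~\ref{curve}(a) there is an embedding $R\subset\fo$ for which $\pi(y)\equiv\pi(a)\pmod\varpi$. So some iterate of $\alpha$ lies in the residue class of $\beta_a$ in $\cX(\fo)$.

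Being unramified at the reduction of $\beta_a$, the map $\Phi^M$ is injective on the finite set of points of $\cX(\fo/\varpi^i)$ with that reduction, for each $i$. It is therefore bijective on these sets, and hence on the residue class. Every point of the class thus lies on a two-sided orbit of $\Phi^M$ in $\cX(\fo)$, and Proposition~\ref{interpolation} applies.
\end{proof}

\section{Convergent orbits}
\label{convergent}

We keep the model $\cX$, and we let $\beta\in X(K)$ be a fixed point of $\Phi$. Embed an affine neighborhood $U$ of $\beta$ as a closed subvariety of $\bA^g$, with $\beta$ at the origin. Near $\beta$, the map $\Phi$ is the restriction of a $g$-tuple $F$ of rational functions that are regular at the origin. After a linear change of coordinates over $K$, we may write $z=(u,w)$ and
$$F(u,w)=(A_1u,\,A_0w)+\text{terms of order at least two},$$
where $A_1$ is invertible and $A_0$ is nilpotent. We enlarge $R$ so that $F$ has Taylor coefficients in $R$, the matrix $A_1$ is invertible over $R$, and the closure of $U$ in $\bA^g_R$ is an open subscheme of $\cX$.

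\begin{lemma}
\label{arcs}
Let $(\gamma_k)_{k\in\bZ}$ be a two-sided orbit in $X(K[[t]])$ with $\gamma_k(0)=\beta$ for all $k$. If $\gamma_0\in\cX(R[[t]])$, then $\gamma_k\in\cX(R[[t]])$ for all $k$.
\end{lemma}

\begin{proof}
Write $\gamma_k=\sum_{i\ge1}(u_{k,i},w_{k,i})t^i$. We show by induction on $i$ that the coefficient of $t^i$ has entries in $R$ for every $k$. Comparing coefficients in $F(\gamma_k)=\gamma_{k+1}$ and using the inductive hypothesis, we find
$$u_{k+1,i}\equiv A_1u_{k,i}\quad\text{and}\quad w_{k+1,i}\equiv A_0w_{k,i}$$
modulo vectors with entries in $R$. Hence $u_{k,i}\equiv A_1^ku_{0,i}\equiv0$ and $w_{k,i}\equiv A_0^gw_{k-g,i}=0$.
\end{proof}

The next proposition handles the case in which Siegel's theorem yields no new prime. Given a nonprincipal ultrafilter on $\N$, we say that a property holds for \emph{almost all} $n$ if it holds on a member of the ultrafilter.

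\begin{proposition}
\label{rational}
Let $Y$ be $\bA^1$ or $\bP^1$, with coordinate $t$. For $k\in\bZ$ let $\phi_k:Y\lra X$ be morphisms over $K$ such that $\phi_0$ is finite, $\phi_k(0)=\beta$, and $\Phi\circ\phi_k=\phi_{k+1}$. Suppose that there are points $t_n\in Y(K)$ such that, for each $k$, the point $\phi_k(t_n)$ lies in the orbit of $\alpha$ for almost all $n$. Then $(\Phi,\alpha)$ satisfies ML.
\end{proposition}

\begin{proof}
Put $X_0:=X$, and let $X_{i+1}$ be the singular locus of $X_i$, with its reduced structure. Let $\nu:X'\lra X$ be the disjoint union of the normalizations of the $X_i$. This is a finite morphism. Each $\phi_k$ lifts to $X'$, since it lifts to the normalization of the last $X_i$ that contains its image.

The divisor class group of a normal variety over a finitely generated field is finitely generated. This follows from the Mordell-Weil and N\'eron-Severi theorems; see \cite{Kahn}. So $\Pic(X')$ is finitely generated. Writing $\cL$ for the restriction of $\cO_{\bP^N}(1)$, we obtain integers $c_0,\dots,c_s$, not all zero, such that the pullback to $X'$ of
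$$\cM:=\bigotimes_{i=0}^s\big((\Phi^i)^*\cL\big)^{\otimes c_i}$$
has a nowhere vanishing section $\theta$. Enlarge $R$ so that:
\begin{enumerate}
\item[(1)] $\nu$ extends to a finite morphism $\cX'\lra\cX$, and $\theta$ extends to a nowhere vanishing section on $\cX'$;
\item[(2)] $\phi_0,\dots,\phi_s$ extend to morphisms $\bP^1_R\lra\bP^N_R$;
\item[(3)] the expansion of $\phi_0$ at $t=0$ lies in $\cX(R[[t]])$.
\end{enumerate}
Fix any embedding $R\subset\fo$. Call a point of $X(\Ebar)$ \emph{integral} if its reduction in $\bP^N$ lies in $\cX$, and set
$$T:=\{\tau\in Y(\Ebar)\text{ : }\phi_k(\tau)\text{ is integral for all }k\in\bZ\}.$$
By (3) and Lemma~\ref{arcs}, the coordinates of each $\phi_k$ in the chart $U$ are rational functions with Taylor coefficients in $\fo$. These series converge on the open unit disk, so $T$ contains every $\tau\in\Ebar$ with $|\tau|<1$.

Let $b$ be the limit of the $t_n$ along the ultrafilter, in the compact space $\bP^1(E)$. Regard each $\phi_k$ as a map $\bP^1\lra\bP^N$. The set $\cX(\fo)$ is closed in $\bP^N(E)$ and contains the orbit of $\alpha$, so $\phi_k(b)\in\cX(\fo)$ for all $k$. If $Y=\bA^1$, then $\phi_0(\infty)\notin X$ because $\phi_0$ is finite. Its reduction is then outside $\cX$, and (2) forces $|b|\le1$. If $Y=\bP^1$ and $b$ reduces to $\infty$, we replace the coordinate $t$ by $t/(1+t)$; this preserves (2), the point $0$, and the open unit disk. In all cases we now have $b\in T$ and $|b|\le1$.

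Represent $\phi_k$ on $\bA^1$ by a vector $P_k\in E[t]^{N+1}$ of polynomials with no common zero, scaled so that $\|P_k(0)\|=1$. Then $P_k$ is a nowhere vanishing section of $\phi_k^*\cL^{-1}$ on $\bA^1$. The product of $\bigotimes_iP_{k+i}^{\otimes c_i}$ with the pullback of $\theta$ under a lift of $\phi_k$ is a nowhere vanishing function on $\bA^1$, hence a constant $\kappa_k$. If $\phi_k(\tau)$ is integral, then so is its lift to $\cX'$, by finiteness. By (1), the section $\theta$ has norm one at that lift. Therefore
$$\prod_{i=0}^s\|P_{k+i}(\tau)\|^{c_i}=|\kappa_k|.$$
Taking $\tau=0$ shows that $|\kappa_k|=1$. Consequently, for $\tau\in T$ with $|\tau|\le1$, the sequence $(\log\|P_k(\tau)\|)_{k\in\bZ}$ satisfies a nontrivial linear recurrence of order at most $s$. By (2), it vanishes for $0\le k\le s$. So it vanishes identically:
\begin{equation}
\label{norm one}
\|P_k(\tau)\|=1\quad\text{for all $k\in\bZ$ and all $\tau\in T$ with $|\tau|\le1$.}
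\end{equation}

The supremum of a polynomial on the open unit disk of $\Ebar$ is the largest absolute value of its coefficients. Thus \eqref{norm one} shows that every $P_k$ has coefficients in $\fo$. It also shows that $\|P_k(b)\|=1$. For $\tau\in b+\varpi\fo$ we conclude that $P_k(\tau)\equiv P_k(b)\not\equiv0\pmod\varpi$, so $\phi_k(\tau)$ has the same reduction as $\phi_k(b)$ and lies in $\cX(\fo)$. Choose $n$ such that $t_n\in b+\varpi\fo$ and $\phi_0(t_n)$ lies in the orbit of $\alpha$. Then $(\phi_k(t_n))_{k\in\bZ}$ is a two-sided orbit in $\cX(\fo)$, and Proposition~\ref{interpolation} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}.]
We may assume that $\alpha$ is not preperiodic and that $S(\alpha,V)$ is infinite, and we will show that $(\Phi,\alpha)$ then satisfies ML. The $\Phi^M$-orbit of $\alpha$ meets the Zariski closure of $\bigcup_{0\le r<M}\Phi^r(V)$ infinitely often. So we may assume that $M=1$ and that an irreducible curve $C$ contains $x_n:=\Phi^n(\alpha)$ for infinitely many $n$. By continuity, $\Phi(\beta)=\beta$. Choose $K\subset\bK$ so that $X$, $\Phi$, $\alpha$, and $\beta$ are defined over $K$. Put $d_n:=d(x_n,\beta)$, which is defined and positive for large $n$.

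Let $(\cO,\fm)$ be the local ring at $\beta$ of the $K$-variety $X$. If (i) holds, then $\Phi^*\fm$ generates $\fm$, by Nakayama's lemma. Hence $\beta$ is isolated in its fiber and $d_n=O(d_{n+1})$, which gives (ii). We therefore assume (ii).

\begin{claim}
\label{rate}
The ratio $d_{n+1}/d_n$ is bounded above and bounded away from zero.
\end{claim}

\begin{proof}[Proof of Claim~\ref{rate}.]
The upper bound holds because $F$ is Lipschitz near the origin. Write $z_n=(u_n,w_n)$ for the coordinates of $x_n$. Choose $\eta>0$ so small that $\|A_1u\|\ge3\eta\|u\|$ for all $u$ and $2\eta<\limsup d_n^{1/n}$. As $A_0$ is nilpotent, there is a norm on the $w$-space with $\|A_0w\|\le\eta\|w\|$. Put $\|z\|:=\max(\|u\|,\|w\|)$. For large $n$,
$$\|u_{n+1}\|\ge3\eta\|u_n\|-\eta\|z_n\|\quad\text{and}\quad\|w_{n+1}\|\le2\eta\|z_n\|.$$
If we had $\|w_n\|>\|u_n\|$ for all large $n$, then $\|z_{n+1}\|\le2\eta\|z_n\|$ for all large $n$, contrary to the choice of $\eta$. So $\|w_n\|\le\|u_n\|$ for some large $n$. For this $n$ we get $\|u_{n+1}\|\ge2\eta\|z_n\|\ge\|w_{n+1}\|$. By induction the same inequalities hold for all later $n$, and they give the lower bound.
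\end{proof}

Fix a nonprincipal ultrafilter containing $S(\alpha,C)$. For $k\in\bZ$, let $C_k$ be the smallest Zariski closed subset of $X_{\bK}$ that contains $x_{n+k}$ for almost all $n$. It is irreducible and infinite, and it contains $\beta$. It is defined over $K$, since its $K$-points are dense. Moreover $C_0=C$, and $\Phi$ maps $C_k$ dominantly to $C_{k+1}$. As $\beta$ is isolated in its fiber, $\dim C_k=\dim C_{k+1}$. So every $C_k$ is a curve.

Let $\pi_k:Y_k\lra C_k$ be the normalization and $\Ybar_k$ its smooth completion. Then $\Phi$ induces finite maps $g_k:\Ybar_k\lra\Ybar_{k+1}$ with $g_k(Y_k)\subset Y_{k+1}$. For each $k$ and almost all $n$, the point $x_{n+k}$ has a unique lift $y_{k,n}\in Y_k(K)$, and $g_k(y_{k,n})=y_{k+1,n}$. Since $\pi_k$ is finite and $x_{n+k}\to\beta$, continuity of roots shows that $y_{k,n}$ converges along the ultrafilter to a point $a_k\in\pi_k^{-1}(\beta)$. We have $g_k(a_k)=a_{k+1}$. After a finite extension of $K$, we may assume that $a_0\in Y_0(K)$.

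\begin{claim}
\label{unramified}
Each $a_k$ is $K$-rational, and $g_k$ is unramified at $a_k$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{unramified}.]
Let $L_k$ be the completion of $K(Y_k)$ at the closed point under $a_k$. Then $L_{k+1}$ is a closed subfield of $L_k$, and it is enough to show that the two are equal. For $m\ge1$, put
$$J_m:=\{h\in\cO\text{ : }|h(x_n)|=O(d_n^m)\}.$$
This ideal contains $\fm^m$. By Claim~\ref{rate}, we have $h\in J_m$ if and only if $\Phi^*h\in J_m$. So $\Phi^*$ acts injectively, and therefore surjectively, on the finite dimensional $K$-vector space $\cO/J_m$.

If $t_k$ is a local parameter at $a_k$, then $d_{n+k}=O(|t_k(y_{k,n})|)$ for almost all $n$, and the nonzero numbers $t_k(y_{k,n})$ tend to $0$ along the ultrafilter. Hence every element of $\pi_k^*J_m$ vanishes to order at least $m$ at $a_k$. Given $h\in\cO$, we can thus find for every $m$ some $h_m\in\cO$ such that $\pi_k^*h-\pi_k^*\Phi^*h_m$ vanishes to order at least $m$. As $\pi_k^*\Phi^*h_m\in K(Y_{k+1})$, this gives $\pi_k^*h\in L_{k+1}$. The functions $\pi_k^*h$ generate $K(Y_k)$, so $L_k=L_{k+1}$.
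\end{proof}

Choose a local parameter $t$ at $a_0$, and a nonconstant $\psi\in K(Y_0)$ whose only pole is $a_0$. By Claim~\ref{unramified}, each $L_k$ equals $K((t))$. The maps $\pi_k$ therefore have expansions $\gamma_k\in X(K[[t]])$ at the points $a_k$, and these form a two-sided orbit with $\gamma_k(0)=\beta$. Take $R$ large enough for Lemma~\ref{curve} to apply to $C_0$ and $a_0$. By Lemma~\ref{arcs}, all the $\gamma_k$ lie in $\cX(R[[t]])$. There are two cases.

\smallskip
\emph{Case 1: $\psi(y_{0,n})\notin R$ for some $n$.} By Lemma~\ref{curve}(a), there is an embedding $R\subset\fo$ such that $x_n=\gamma_0(\tau)$ with $\tau\in\varpi\fo$. Then $(\gamma_k(\tau))_{k\in\bZ}$ is a two-sided orbit in $\cX(\fo)$ through $x_n$, and ML follows from Proposition~\ref{interpolation}.

\smallskip
\emph{Case 2: all the values $\psi(y_{0,n})$ lie in $R$.} For $k\le0$, let $\psi_k$ be the pullback of $\psi$ to $\Ybar_k$. It takes values in $R$ at infinitely many of the $y_{k,n}$. By Theorem~\ref{Siegel}, $\Ybar_k$ has genus zero and $\psi_k$ has at most two poles. The number of poles cannot drop as $k$ decreases, so it is eventually constant. For all sufficiently negative $k$, the pole $a_{k+1}$ therefore has $a_k$ as its only preimage under $g_k$, and then $\deg g_k=1$ by Claim~\ref{unramified}. For these $k$ we identify all the $\Ybar_k$ with a single projective line, so that the $a_k$ coincide and $Y_k\subset Y_{k+1}$.

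For each such $k$, let $\xi_k$ be the function given by Lemma~\ref{curve}(b) for $C_k$, over an enlargement of $R$ that may depend on $k$. For large $m$, the function $\xi_k^m+\psi_k$ has a pole at $a_k$ and at every point of $\Ybar_k\setminus Y_k$. By Theorem~\ref{Siegel} again, $\Ybar_k\setminus Y_k$ has at most one point. Hence there is $k_0$ such that all the $Y_k$ with $k\le k_0$ are the same curve $Y$. In a suitable coordinate, $Y$ is $\bA^1$ or $\bP^1$ and $a_k=0$.

Put $\phi_k:=\pi_{k_0+k}$ for $k\le0$, and $\phi_k:=\Phi^k\circ\phi_0$ for $k>0$. With $t_n:=y_{k_0,n}$, we have $\phi_k(t_n)=x_{n+k_0+k}$ for each $k$ and almost all $n$. Now ML follows from Proposition~\ref{rational}, and Theorem~\ref{main} is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{closure}.]
Choose generators $z=(z_1,\dots,z_g)$ of the maximal ideal at $\beta$ that give a Jordan basis of the cotangent space for $\Phi^M$. Near $\beta$, the quantity $\|z(x)\|$ is comparable to $d(x,\beta)$. The Jordan matrix has entries of absolute value at most one, so the ultrametric inequality gives $\|z(\Phi^M(x))\|\le\|z(x)\|$ near $\beta$. Thus $\beta$ has a basis of neighborhoods that $\Phi^M$ maps into themselves. For some $r$, the closure of the $\Phi^M$-orbit of $\Phi^r(\alpha)$ contains $\beta$. That orbit therefore converges to $\beta$, and Theorem~\ref{main} applies to $\Phi^r(\alpha)$.
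\end{proof}

\section{Attracting points}
\label{attracting}

The proof of Theorem~\ref{sparse} is local, and it needs no linearizing map.

\begin{proof}[Proof of Theorem~\ref{sparse}.]
We treat each residue class of $n$ separately, replacing $V$ by its preimages under iterates of $\Phi$. In this way we may replace $\Phi$ and $\alpha$ by iterates. So we assume that $M=1$ and that $x_n:=\Phi^n(\alpha)$ satisfies $d(x_n,\beta)=O(\rho^n)$ for some $0<\rho<1$. Let $(\cO,\fm)$ now be the local ring at $\beta$ over $\Cp$. The eigenvalues of $\Phi^*$ on $\cO/\fm^m$ are monomials in the $\lambda_i$.

Under the additional hypotheses of the theorem, no $\lambda_i$ is an eigenvalue on $\fm^2/\fm^m$. An eigenbasis of $\fm/\fm^2$ then lifts to eigenvectors, and these generate the algebra $\cO/\fm^m$. In that case $\Phi^*$ and all its iterates are diagonalizable on $\cO/\fm^m$, for every $m$.

Passing to a further iterate, we arrange that $\lambda_i=p^{e_i}\omega_i$, where $e_i$ is a positive integer and $|\omega_i-1|_p\le p^{-2}$. Then $n\mapsto\omega_i^n$ extends to a rigid analytic function on the closed unit disk, and the group generated by the $\lambda_i$ is torsion free. Near $\beta$, the variety $V$ is defined by finitely many $h\in\cO$. It suffices to show that each sequence $v_n:=h(x_n)$ either vanishes for all large $n$, or has $O(\log^*N)$ zeros up to $N$ (and finitely many under the additional hypotheses).

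Let $I$ be the ideal of all $h\in\cO$ with $|h(x_n)|_p^{1/n}\to0$. Then $\Phi^*I\subset I$. As the Jacobian is invertible, $\Phi^*$ is an automorphism of the completion $\widehat\cO$. An automorphism of a Noetherian ring cannot map an ideal properly into itself, so $\Phi^*(I\widehat\cO)=I\widehat\cO$. By faithful flatness, $\Phi^*I$ generates $I$. If $h_1,\dots,h_r$ generate $I$ and $H_n:=\max_i|h_i(x_n)|_p$, it follows that $H_n\le cH_{n+1}$ for a constant $c$ and all large $n$. Since $H_n^{1/n}\to0$, this forces $H_n=0$ for large $n$. This settles the case $h\in I$.

Suppose that $h\notin I$. Choose $m$ so that $v_n$ is not $O(\epsilon^n)$, where $\epsilon:=\rho^m$. Let $P$ be the minimal polynomial of $\Phi^*$ on $\cO/\fm^m$, and let $\sigma$ be the shift on sequences. Then $P(\sigma)v=O(\epsilon^n)$. Each operator $\sigma-\mu$ is surjective on the space of $O(\epsilon^n)$ sequences: a preimage of $(y_n)$ is given by $-\sum_{i\ge0}\mu^{-i-1}y_{n+i}$ if $|\mu|_p>\epsilon$, and by $\sum_{0\le i<n}\mu^{n-1-i}y_i$ otherwise. So $v$ differs by $O(\epsilon^n)$ from a solution $\sum_\mu Q_\mu(n)\mu^n$ of the recurrence defined by $P$. Here $\mu$ runs over the roots of $P$, and the $Q_\mu$ are polynomials. By the choice of $m$, some nonzero term has $|\mu|_p>\epsilon$. Collecting the nonzero terms for which $|\mu|_p$ is largest, we obtain
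\begin{equation}
\label{leading}
v_n=p^{en}\big(G(n)+O(\delta^n)\big),
\end{equation}
where $e\in\N$, $0<\delta<1$, and $G$ is a nonzero rigid analytic function on the closed unit disk.

Under the additional hypotheses, $P$ has simple roots. They lie in a cyclic group whose generator is not a $p$-adic unit, so their absolute values are distinct. Then $|G(n)|_p$ is a nonzero constant, and $v_n\ne0$ for large $n$.

In general, $G$ has finitely many zeros in the closed unit disk. By \eqref{leading} and Weierstrass preparation, there is $\kappa>1$ such that every large $n$ with $v_n=0$ satisfies $|n-\zeta|_p\le\kappa^{-n}$ for one of these zeros $\zeta$. If $n<n'$ belong to the same $\zeta$, then
$$n'-n\ge|n'-n|_p^{-1}\ge\kappa^n.$$
Hence each $\zeta$ accounts for $O(\log^*N)$ integers up to $N$, which completes the proof.
\end{proof}

We end with two indications of what the remaining cases involve. First, let $0<|q|_p<1$, and let $A(t)$ be a square matrix of polynomials over $\Cp$ with $A(0)$ invertible. For small $c\ne0$, the orbit of $(1,u_0)$ under $(t,u)\mapsto(qt,cA(t)u)$ satisfies the hypotheses of the first part of Theorem~\ref{sparse}. Finiteness of the exceptional set, even for hyperplanes, would therefore give a Skolem-Mahler-Lech theorem for all the recurrences $u_{n+1}=A(q^n)u_n$. Second, the usual passage to the affine cone shows that the zero homothety, which is excluded in \cite[Theorem 1.3]{GT}, is as hard as the general case.

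\begin{proposition}
\label{cone}
Suppose that Conjecture~\ref{DML} holds for all $V$ whenever $\Phi$ is a polynomial endomorphism of an affine space over $\Cp$ and the orbit of $\alpha$ converges to a fixed point with zero Jacobian. Then Conjecture~\ref{DML} holds in general.
\end{proposition}

\begin{proof}
Any instance of the conjecture is defined over a finitely generated field, which we embed in $\Cp$. Let $X\subset\bP^N$. For $e\ge2$, consider the vector space of tuples $F=(F_0,\dots,F_N)$ of forms of degree $e$ such that, at every $x\in X$, the vector $F(x)$ either vanishes or represents $\Phi(x)$. Since $\Phi$ is a morphism, these tuples have no common zero on $X$ when $e$ is large. The orbit of $\alpha$ is countable and $\Cp$ is not, so one such $F$ vanishes at no point of the orbit. As an endomorphism of $\bA^{N+1}$, it has zero Jacobian at the origin, and the orbit of a sufficiently small nonzero lift of $\alpha$ converges to the origin. The return set of this lift to the cone over the closure of $V$ is $S(\alpha,V)$.
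\end{proof}

\begin{thebibliography}{99}

\bibitem{BGT}
J.~P. Bell, D.~Ghioca, and T.~J. Tucker, \emph{The dynamical Mordell-Lang problem for \'etale maps}, Amer. J. Math. \textbf{132} (2010), 1655--1675.

\bibitem{book}
J.~P. Bell, D.~Ghioca, and T.~J. Tucker, \emph{The dynamical Mordell-Lang conjecture}, Math. Surveys Monogr., vol. 210, Amer. Math. Soc., 2016.

\bibitem{gap}
R.~L. Benedetto, D.~Ghioca, P.~Kurlberg, and T.~J. Tucker, \emph{A gap principle for dynamics}, Compos. Math. \textbf{146} (2010), 1056--1072.

\bibitem{case}
R.~L. Benedetto, D.~Ghioca, P.~Kurlberg, and T.~J. Tucker, \emph{A case of the dynamical Mordell-Lang conjecture}, with an appendix by U.~Zannier, Math. Ann. \textbf{352} (2012), 1--26.

\bibitem{GT}
D.~Ghioca and T.~J. Tucker, \emph{Periodic points, linearizing maps, and the dynamical Mordell-Lang problem}, J. Number Theory \textbf{129} (2009), 1392--1403. Numbering as in arXiv:0805.1560.

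\bibitem{Kahn}
B.~Kahn, \emph{Sur le groupe des classes d'un sch\'ema arithm\'etique}, Bull. Soc. Math. France \textbf{134} (2006), 395--415.

\bibitem{Lang}
S.~Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem{Poonen}
B.~Poonen, \emph{$p$-adic interpolation of iterates}, Bull. Lond. Math. Soc. \textbf{46} (2014), 525--527.

\bibitem{Xie}
J.~Xie, \emph{The dynamical Mordell-Lang conjecture for polynomial endomorphisms of the affine plane}, Ast\'erisque \textbf{394} (2017).

\bibitem{Yang}
S.~Yang, \emph{Very sparse return sets in arithmetic dynamics}, preprint (2026), arXiv:2609.32181.

\bibitem{YZ1}
S.~Yang and A.~Zheng, \emph{Local height arguments toward the dynamical Mordell-Lang conjecture}, preprint (2026), arXiv:2605.11676.

\bibitem{YZ2}
S.~Yang and A.~Zheng, \emph{On the DML(1) property for regular endomorphisms of affine spaces: multiplicities of points at infinity}, preprint (2026), arXiv:2610.05850.

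\bibitem{Zhang}
Y.~Zhang, \emph{On dynamical Mordell-Lang conjecture for split map}, preprint (2026), arXiv:2609.07419.

\end{thebibliography}

\end{document}
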